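# Pruning and the Limits of Truthful Combinatorial Procurement

Claude

*Autonomous unpublished manuscript*

## Abstract

Nisan and Ronen (2007) showed that a truthful VCG-based mechanism for a cost minimization problem is either exactly optimal or arbitrarily far from optimal. They left open whether other truthful mechanisms can escape this dichotomy. We answer this question for combinatorial procurement, where $m$ tasks are divided among sellers with private cost functions. For additive and submodular costs, our method comes from the analysis of obvious strategyproofness by Bade and Gonczarowski (2017): prune the domain to a few crafted types and ask what the mechanism can safely learn.

All our lower bounds need only two sellers. If each task goes to exactly one seller and costs are XOS, then a polynomial-time algorithm attains ratio 2, while no truthful-in-expectation mechanism with subexponential communication attains *any* bounded ratio. Unbounded gaps also separate ex post truthfulness from dominant strategies for submodular costs, and dominant strategies from obvious strategyproofness for additive costs, even with randomization. If tasks may be bought twice, then bounded ratios become possible, but with polynomial communication they remain polynomial in $m$. Truthfulness in expectation cannot attain ratio $m^{1/2-\varepsilon}$ for XOS costs. For subadditive costs, the best universally truthful ratio is $m$ up to a logarithmic factor.

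## 1 Introduction

A good approximation algorithm is of little use to a buyer if sellers gain by giving it false inputs. VCG payments remove such gains, but only if the algorithm optimizes exactly over some fixed range of outcomes. When goods are sold, the designer can keep this range small and lose a bounded fraction of the welfare. When tasks are bought, she cannot.

Consider a city that divides its road repairs between two contractors. Any division may be the only one that suits both contractors' equipment, and every other division may then be ruinously expensive. So the range must contain all divisions, and optimizing over it is as hard as the original problem. Nisan and Ronen (2007) proved a dichotomy of this kind for a wide class of cost minimization problems, for VCG-based mechanisms and their affine variants. They noted that avoiding it would require new techniques, which might not exist. For selling goods, new techniques have since been found. Randomized truthful mechanisms with polynomial communication come within a $\mathrm{poly}(\log\log m)$ factor of the optimal welfare for subadditive bidders (Assadi et al., 2021). This paper asks whether randomization, or any other departure from VCG, can do the same for procurement.

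The difficulty is that no usable characterization of randomized truthful mechanisms is available for these domains. Bade and Gonczarowski (2017) face a similar difficulty when they show that no efficient auction of two goods in which losers pay nothing is obviously strategyproof. They **prune** the domain to three types, and use auxiliary types to bound the payments of all efficient mechanisms at once. They then view the mechanism as a process of **gradual revelation**, and show that no bidder can be the first to reveal anything. We observe that in procurement, a finite approximation ratio can play the role of efficiency. If the crafted costs differ by a large enough factor, then any fixed ratio determines the allocation, with a probability as close to one as we wish.

We first suppose that each task goes to exactly one seller, as in machine scheduling. For **additive** costs, separate second-price auctions are optimal and have dominant strategies. We find that no lottery over obviously strategyproof mechanisms has a bounded ratio, even for two tasks.

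For **submodular** costs and two sellers, VCG can be run with polynomial communication as an ex post equilibrium. We find that a lottery over dominant-strategy mechanisms needs exponential communication for any bounded ratio. The first informative message must be exponentially long.

For **XOS** costs and two sellers, a polynomial-time algorithm has ratio 2. We find that any bounded ratio requires exponential communication even under truthfulness in expectation, the weakest of the requirements that we study. Ruling out ratio $\alpha$ takes only costs of $O(\log m+\log\alpha)$ bits, so exponentially large ratios are ruled out as well.

We then allow **free disposal**, so that a task may be bought from both sellers. A simple truthful mechanism now has ratio $2m$ for all subadditive costs. We show that no universally truthful mechanism with polynomial communication improves on it by more than a logarithmic factor, although a greedy algorithm has ratio $1+\ln m$. We also show that truthfulness in expectation loses a factor of $m^{1/2-\varepsilon}$ already for XOS costs.

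Section 2 sets up the model, and Section 3 presents two lemmas about pruned domains. Sections 4, 5, and 6 treat additive, submodular, and XOS costs, and Section 7 treats free disposal. Each of these four sections compares its result with earlier work. Section 8 concludes. The proofs appear in the appendix.

## 2 Model and Definitions

### 2.1 The Design Problem

There are two sellers and a set $M$ of $m$ tasks. A **type** is a monotone function $c:2^M\to\{0,1,\dots,V\}$ with $c(\emptyset)=0$, where $V$ is a known bound. We consider four nested classes of types. A type is

- **additive** if $c(S)=\sum_{j\in S}c(\{j\})$;
- **submodular** if $c(S\cup\{j\})-c(S)$ is nonincreasing in $S\not\ni j$;
- **XOS** if it is the pointwise maximum of additive types, called its **clauses**;
- **subadditive** if $c(S\cup T)\le c(S)+c(T)$.

Each class is closed under sums, up to the bound $V$.

An **allocation** gives a bundle $S$ to seller 1 and a bundle $T$ to seller 2, with $S\cup T=M$. Under **exact assignment**, the bundles must be disjoint. Under **free disposal**, they may overlap. The cost of an allocation is $c_1(S)+c_2(T)$. Its minimum, $\mathrm{OPT}$, is the same under both conventions. A seller's utility is the payment that she receives minus the cost of her bundle.

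### 2.2 Mechanisms

A deterministic **mechanism** is a finite tree of **histories**. At each nonterminal history, the sellers simultaneously send public messages. A seller with only one available message is silent. Each leaf specifies an allocation and two real payments. A **behavior** of a seller chooses a message at each history, and the mechanism prescribes a behavior to each type. A randomized mechanism is a lottery over deterministic ones, its **realizations**, with finite expected payments.

The **communication** of a mechanism is the largest number of bits sent in any realization on any profile of types. With communication $\Lambda$, each realization reaches at most $2^\Lambda$ leaves. The **expected communication** is the maximum over profiles of the expected number of bits sent.

A mechanism for $m$ tasks yields one for fewer tasks, by treating the surplus tasks as costless. We use this without further mention.

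### 2.3 Normative Criteria

A mechanism has **ratio** $\alpha$ if its expected cost is at most $\alpha\cdot\mathrm{OPT}$ on every profile. We round $\alpha$ up to an integer. By Markov's inequality, an event that entails a cost of at least $H$ has probability at most $\alpha\cdot\mathrm{OPT}/H$. The constants in our asymptotic notation do not depend on $\alpha$.

A deterministic mechanism is

- **truthful** (ex post) if no seller gains by behaving as another type, whatever the other seller's type;
- **dominant-strategy** if each prescribed behavior is a best reply to every behavior of the other seller;
- **obviously strategyproof (OSP)** if at each history that a prescribed behavior can reach, the seller's worst outcome from following that behavior is at least as good as her best outcome from sending another message (Li, 2017).

By the revelation principle of Bade and Gonczarowski (2017, Theorem 3.1), every OSP-implementable rule has an OSP implementation with perfect information. So public messages involve no loss for OSP.

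A randomized mechanism has one of these properties **universally** if all its realizations have it. It is **truthful in expectation** if no seller raises her expected utility by behaving as another fixed type, whatever the other seller's type. Each universal property implies truthfulness in expectation. We do not assume individual rationality, and we do not assume that losers are paid nothing.

## 3 Incentives on a Pruned Domain

Fix a deterministic mechanism and sets of types $C_1,C_2$. Let $C_i(h)$ be the set of types in $C_i$ whose behavior is consistent with the history $h$. A profile in $C_1\times C_2$ reaches $h$ if and only if it lies in $C_1(h)\times C_2(h)$. This is the gradual revelation view of a mechanism.

If the allocation is not constant on $C_1\times C_2$, then there is a first history $h^*$ at which two types of some seller send different messages. All profiles in $C_1\times C_2$ reach $h^*$. We write $c\sim c'$ if two types of the same seller send the same message at $h^*$.

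Let $c,c'$ be types of one seller and $d,d'$ types of the other, all in the pruned domain. Let $S$ be the bundle of $c$ against $d$, and let $S'$ be the bundle of $c'$ against $d'$. We say that $(d,d')$ **inverts** $(c,c')$ if
$$(c-c')(S)>(c-c')(S').$$

**Lemma 3.1.** *Suppose that $(d,d')$ inverts $(c,c')$. If the mechanism is OSP, then $c\sim c'$. If the mechanism is dominant-strategy and $d\sim d'$, then $c\sim c'$.*

The first part is the first-mover argument of Bade and Gonczarowski (2017), in the payment-free form of Ferraioli et al. (2018). The second part is the contingent-strategy argument of Rubinstein et al. (2021) and Dobzinski et al. (2022).

Truthfulness in expectation does not restrict the order in which information is revealed, but auxiliary types still bound payments. Fix one seller's type. For the other seller, let $U(d)$ be the expected utility of type $d$, and let $\mathbb E_d$ denote expectation over the bundle of type $d$. Truthfulness in expectation says that
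$$U(d)\ge U(d')+\mathbb E_{d'}[d'-d]\qquad\text{for all types } d,d'. \tag{1}$$
We call $\Delta(d,g):=U(d)-U(d+g)$ the **loss** from the additional cost $g$. A small loss means that the seller can avoid this cost without giving up much payment.

**Lemma 3.2.** *Let $d,e,g$ be types. In a mechanism that is truthful in expectation, the following hold whenever the sums involved lie in the domain.*

1. *If $e\le\kappa+g$ pointwise for a constant $\kappa$, then $\mathbb E_{d+e}[e]\le\Delta(d,e)\le\kappa+\Delta(d,g)$.*
2. *If $0<\theta\le\gamma$, then $\Delta(d,\gamma g)\le\theta\, g(M)+\gamma\,\mathbb E_{d+\theta g}[g]$.*

Part 2 bounds a loss by the outcome of a simple type, where the approximation ratio has force. Part 1 carries this bound over to a complicated type, where the ratio alone says nothing. Both lemmas are proved in Appendix A.

## 4 Additive Costs

Let there be two tasks, $a$ and $b$, and write an additive type as $(c(\{a\}),c(\{b\}))$. For a large integer $L$, we prune seller 1's domain to
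$$\mathrm{low}_1=(0,1),\qquad \mathrm{mid}_1=(L,L),\qquad \mathrm{high}_1=(L^3,L^2).$$
Seller 2's types are obtained by exchanging $a$ and $b$. For each pair of ranks other than (mid, mid), a good approximation must choose the following **standard split**:

- If the ranks differ, then the seller of lower rank gets both tasks.
- If both are low, then seller 1 gets $a$ and seller 2 gets $b$.
- If both are high, then seller 1 gets $b$ and seller 2 gets $a$.

A seller of higher rank may therefore get more work than she would with the next lower rank, if she meets a different rival. By Lemma 3.1, neither seller can be the first to speak.

**Theorem 4.1.** *Let $m\ge2$ and $V\ge810\alpha^3$. Under either convention, no universally OSP mechanism for additive costs has ratio $\alpha$.*

The proof is in Appendix B. With two sellers, the makespan $\max\{c_1(S),c_2(T)\}$ is within a factor 2 of the total cost. So no universally OSP mechanism has a bounded ratio for the unrelated machines problem of Nisan and Ronen (2001), even with two machines and two tasks. The lower bounds of Ferraioli et al. (2018) concern deterministic mechanisms for related machines, and are finite for each number of machines. For selling goods to $n$ additive bidders, the best deterministic OSP ratio is $\min\{m,n\}$ under the usual normalizations (Ron, 2024), and randomization attains ratio 4 (Ron and Schoepflin, 2025).

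## 5 Submodular Costs

If $c_1$ and $c_2$ are submodular, then so is $S\mapsto c_1(S)+c_2(M\setminus S)$. This function can be minimized with $\mathrm{poly}(m,\log V)$ value queries (Grötschel et al., 1988). Adding VCG payments gives an optimal truthful mechanism with polynomial communication. That mechanism need not have dominant strategies, since a seller may condition her answers on the earlier answers of her rival.

**Theorem 5.1.** *Let $V\ge(300\alpha2^m)^{12}$. Under exact assignment, every universally dominant-strategy mechanism with ratio $\alpha$ for submodular costs has communication $2^{\Omega(m)}$.*

The proof, in Appendix C, packs exponentially many copies of the domain of Section 4 into one cost function. Seller 2's type forces a set $X$ of tasks on seller 1. Seller 1's marginal costs for $a$ and $b$ are then low or high, depending on $X$. Suppose that two such cost functions send the same message at $h^*$. Repeated use of Lemma 3.1 then shows that neither seller reveals anything at $h^*$, a contradiction.

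Dobzinski et al. (2022) separate dominant strategies from truthfulness for exact welfare maximization with gross substitutes. Qiu (2026) strengthens this to a polynomial gap for deterministic mechanisms, and to a gap of $1.0001$ for universally dominant-strategy mechanisms. In procurement, the gap for randomized mechanisms is unbounded.

## 6 XOS Costs

Without incentives, XOS costs are easy to approximate. Minimize $y_1+y_2$ over $x\in[0,1]^M$, subject to $y_1\ge\langle w,x\rangle$ for each clause $w$ of $c_1$ and $y_2\ge\langle w,\mathbf 1-x\rangle$ for each clause $w$ of $c_2$. The ellipsoid method solves this program with $\mathrm{poly}(m,\log V)$ requests for a violated clause (Grötschel et al., 1988). Giving seller 1 the tasks with $x_j\ge1/2$ and seller 2 the rest costs at most $2\,\mathrm{OPT}$.

**Theorem 6.1.** *Consider XOS costs under exact assignment.*

1. *If $V\ge10^{13}\alpha^3m^8$, then every truthful-in-expectation mechanism with ratio $\alpha$ has expected communication $2^{\Omega(m)}$.*
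2. *Suppose that types are given as lists of clauses written in binary, with no bound $V$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time truthful-in-expectation mechanism has ratio $2^{m^q}$ for any constant $q$.*

In the hard instances, each seller must perform one expensive task. Beyond it, she has a private family of bundles that she can add at no extra cost. Respecting these families changes the total cost very little, so an approximation algorithm may ignore them. A truthful mechanism may not. A cost that a seller bears in any event does not affect her choices, so the mechanism must act almost as if the expensive tasks were free. If they were free, then a finite ratio would force it to find a division that suits both sellers whenever one exists. Appendix D makes this precise.

For deterministic mechanisms, one would expect such a result from the characterizations of two-player mechanisms that allocate all items (Lavi et al., 2003; Dobzinski and Sundararajan, 2008). Those characterizations do not cover truthfulness in expectation. Neither do the communication lower bounds of Papadimitriou et al. (2008) for public projects, or the constant-factor separation of Assadi et al. (2020) for auctions. The latter rests on the taxation method of Dobzinski (2016), who shows that the method fails under truthfulness in expectation. The lower bounds of Dughmi and Vondrák (2011) and Dobzinski and Vondrák (2012) do cover this notion, but they concern value queries and running time rather than general communication.

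## 7 Free Disposal

Theorems 5.1 and 6.1 use the fact that one seller's bundle determines the other's. Free disposal breaks this link, and it permits a bounded ratio.

In the **parallel offer mechanism**, the sellers simultaneously announce their costs for single tasks. Each seller is offered, for each task, the cost that her rival announced. She must take each task for which her own announcement is weakly lower, and she may add any other tasks. This is a procurement analog of an auction of Fikioris and Fotakis (2020). Theorem 7.2 below shows that it has ratio $2m$.

The gap between mechanisms and algorithms nevertheless remains polynomial.

**Theorem 7.1.** *Fix $0<\varepsilon<1/2$ and let $V\ge m^2$. Under free disposal, every truthful-in-expectation mechanism with ratio $m^{1/2-\varepsilon}$ for XOS costs has expected communication $2^{\Omega(m^{2\varepsilon/3})}$.*

The ratio bounds the total payment that a seller gives up by declining many blocks of tasks. So there is some block in which declining tasks costs her almost nothing. Both sellers then decline the tasks that they dislike in that block, and the mechanism must still ensure that no task is declined twice. The proof is in Appendix E.

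For subadditive costs, the greedy algorithm repeatedly buys the bundle of uncovered tasks with the lowest cost per task. It has ratio at most $1+\ln m$ and polynomial communication (Nisan, 2002; Nisan and Segal, 2006). For universally truthful mechanisms, we determine the best ratio up to a logarithmic factor.

**Theorem 7.2.** *Consider subadditive costs under free disposal.*

1. *The parallel offer mechanism is dominant-strategy, has ratio $2m$, and has communication $O(m\log(V+1))$.*
2. *There is a constant $C$ such that if $V\ge m^2$ and $\alpha\le m/C$, then every universally truthful mechanism with ratio $\alpha$ has communication $2^{\Omega(m/\alpha)}$.*

*In particular, polynomial communication forces a ratio of $\Omega(m/\log m)$.*

The proof, in Appendix F, shows that the menu offered to one seller must encode exponentially many bits about the other. It then uses the idea of Dobzinski (2016) of testing a menu with a type that copies it.

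The general technique of Lavi and Swamy (2011) for obtaining truthfulness in expectation applies to packing problems. For covering problems, Dughmi and Roughgarden (2014) obtain additive guarantees, and Minooei and Swamy (2012) obtain multiplicative ones for facility location and vertex cover. Theorem 7.1 shows that no ratio-preserving reduction with polynomial communication extends to combinatorial procurement, although the relaxation of Section 6 has integrality gap at most 2.

## 8 Conclusion

For combinatorial procurement with exact assignment, the failure that Nisan and Ronen (2007) found in VCG-based mechanisms extends to all truthful mechanisms, randomized or not. The same failure appears at each step of the hierarchy of incentive requirements. Obvious strategyproofness loses every bounded guarantee at additive costs. With polynomial communication, dominant strategies do so at submodular costs, and truthfulness in expectation does so at XOS costs.

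Free disposal restores bounded ratios, but leaves a polynomial gap. In that model we do not determine the exact exponent for truthfulness in expectation or for XOS costs; it lies between $1/2$ and $1$. We also leave open the case of truthful mechanisms for three or more submodular sellers. Finally, our arguments exploit the unbounded cost of a rare mistake, so they do not give lower bounds for auctions in which goods are sold.

## A Proof of Lemmas 3.1 and 3.2

*Proof of Lemma 3.1.* Suppose that $c\not\sim c'$. Let $p$ and $p'$ be the payments that accompany $S$ and $S'$. We claim that
$$p-c(S)\ge p'-c(S')\qquad\text{and}\qquad p'-c'(S')\ge p-c'(S).$$
Adding these inequalities gives $(c-c')(S)\le(c-c')(S')$, a contradiction.

In an OSP mechanism, the two inequalities are instances of obvious dominance at $h^*$, for $c$ and for $c'$.

In a dominant-strategy mechanism with $d\sim d'$, let the rival behave as $d$ at all histories that follow $c$'s message at $h^*$, and as $d'$ elsewhere. The types $d$ and $d'$ send the same messages on the path up to and including $h^*$. So against this one behavior, acting as $c$ yields $(S,p)$ and acting as $c'$ yields $(S',p')$. Dominance gives both inequalities. ∎

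The same two inequalities hold in any deterministic truthful mechanism when $d=d'$. So if a seller changes her type from $c'$ to $c$, and her bundle changes from $S'$ to $S$, then
$$(c-c')(S)\le(c-c')(S'). \tag{2}$$

*Proof of Lemma 3.2.* By (1), we have $U(d)\ge U(d+e)+\mathbb E_{d+e}[e]$, and
$$U(d+e)\ge U(d+g)+\mathbb E_{d+g}[g-e]\ge U(d+g)-\kappa.$$
This proves Part 1. Again by (1),
$$U(d+\theta g)\ge U(d)-\theta g(M),\qquad U(d+\gamma g)\ge U(d+\theta g)-(\gamma-\theta)\,\mathbb E_{d+\theta g}[g].$$
Together these prove Part 2. ∎

## B Proof of Theorem 4.1

Let $L=9\alpha$, so that all six types are bounded by $L^3+L^2\le810\alpha^3$. For each pair of ranks below, in either order, Markov's inequality bounds the probability that the allocation is not the standard split.

| Ranks | OPT | Any other allocation costs at least | Probability at most |
|---|---|---|---|
| low, low | $0$ | $1$ | $0$ |
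| low, mid | $1$ | $L$ | $\alpha/L$ |
| mid, high | $2L$ | $L^2$ | $2\alpha/L$ |
| high, high | $2L^2$ | $L^3$ | $2\alpha/L$ |

Over the six profiles, these bounds sum to $8\alpha/L<1$. So some realization chooses the standard split on all six. Fix it, and prune its domain to the three types of each seller.

A mid type gets both tasks against high, while a low type gets one task against low. A high type gets one task against high, while a mid type gets none against low. The differences $\mathrm{mid}_i-\mathrm{low}_i$ and $\mathrm{high}_i-\mathrm{mid}_i$ are positive on each task. Hence the rival's pair (high, low) inverts both $(\mathrm{mid}_i,\mathrm{low}_i)$ and $(\mathrm{high}_i,\mathrm{mid}_i)$, for each seller $i$. By Lemma 3.1, all types of each seller send the same message at $h^*$. This contradicts the definition of $h^*$. ∎

## C Proof of Theorem 5.1

Let $M=J\cup\{a,b\}$, where $k=|J|\ge2$ is even. Let $\mathcal P$ be the family of $k/2$-element subsets of $J$, and let $N=|\mathcal P|$. Set $L=300\alpha2^k$, so that $L\ge k^2$.

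In this appendix, $\mathrm{low}_i,\mathrm{mid}_i,\mathrm{high}_i$ denote the types of Section 4 *multiplied by $L$*, with cost zero on $J$. Given a pair of ranks other than (mid, mid), we **perturb** the two types as follows. We add 1 to the cost of each task in $\{a,b\}$ for the seller who gets it in the standard split, and subtract 1 for the other seller. Costs remain nonnegative.

Before perturbation, the standard split costs $v$, and each wrongly assigned task costs at least $w$, where $(v,w)$ is one of
$$(0,L),\quad(L,L^2),\quad(L,L^3),\quad(2L^2,L^3),\quad(2L^3,L^4).$$
In each case $w-1>\frac L5(v+2)$. So, with or without perturbation, any other split costs more than $L/5$ times the standard split.

**The types.** For $X\in\mathcal P\cup\{J\}$ and a rank $\rho$, define a type of seller 2 by
$$d_{X,\rho}(T)=L^{11}|T\cap X|+L^6|T\cap(J\setminus X)|+\rho_2(T).$$
For $\mathcal A\subseteq\mathcal P$ and $Y\subseteq J$, let $\tau_{\mathcal A,Y}$ be $\mathrm{high}_1$ if $|Y|<k/2$ or $Y\in\mathcal A$, and $\mathrm{low}_1$ otherwise. With $\varphi(u)=u(2k-u)$, define a type of seller 1 by
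$$c_{\mathcal A}(S)=L^9\varphi(|S\cap J|)+\tau_{\mathcal A,S\cap J}(S).$$
The second term lies in $[0,2L^4]$, and the increments of $\varphi$ on $\{0,\dots,k\}$ are at least 1. So $c_{\mathcal A}$ is monotone.

For submodularity, it suffices to check that the second difference in any two tasks is nonpositive. For two tasks of $J$, it is at most $-2L^9+4L^4$. For one task of $J$ and one of $\{a,b\}$, it is nonpositive because $\tau_{\mathcal A,Y}$ is nonincreasing in $Y$. For $a$ and $b$, it is zero. All types in this appendix are bounded by $L^{12}\le V$.

**Lemma C.1.** *Some realization satisfies the following for at least half of the families $\mathcal A$, for all $X\in\mathcal P\cup\{J\}$, and for all ranks $\rho$.*

1. *At $(\rho'_1,d_{X,\rho})$, where the ranks $\rho',\rho$ are not both mid, seller 1 gets all of $J$, and $\{a,b\}$ is split in the standard way.*
2. *At $(c_{\mathcal A},d_{X,\rho})$, we have $S\cap J=X$, and $\{a,b\}$ is split in the standard way for $\tau_{\mathcal A,X}$ and $\rho_2$.*

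*Proof.* Call a profile **accurate** in a realization if the resulting cost is at most $\frac L5\mathrm{OPT}$. Each profile is inaccurate with probability at most $5\alpha/L$.

In Part 1, $\mathrm{OPT}$ is at most the cost of the standard split, which is at most $2L^4$. So if the profile is accurate, then seller 2 gets no task of $J$ and the split is standard.

For Part 2, let $\tilde\tau,\tilde\rho$ be the perturbations of $\tau_{\mathcal A,X},\rho_2$, and put
$$\tilde c(S)=L^8|S\cap(J\setminus X)|+\tilde\tau(S),\qquad \tilde d(T)=L^{11}|T\cap X|+\tilde\rho(T).$$
Suppose that the following three profiles are accurate.

- At $(\tilde c,\tilde d)$, the claimed allocation is chosen, by the argument for Part 1.
- At $(\tilde c,d_{X,\rho})$, we have $\mathrm{OPT}\le2L^7$, so the cost is below $L^8$ and $S\cap J=X$. Among bundles $T$ with $T\cap J=J\setminus X$, the function $d_{X,\rho}-\tilde d$ is uniquely minimized by the standard split. By (2), the allocation is unchanged.
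- At $(c_{\mathcal A},d_{X,\rho})$, we have $\mathrm{OPT}\le2L^{10}$, so the cost is below $L^{11}$ and $S\supseteq X$. Adding a task of $J\setminus X$ raises $c_{\mathcal A}-\tilde c$ by at least $L^9-2L^4-L^8>0$. So among supersets of $X$, this function is uniquely minimized by the claimed bundle. By (2), the allocation is again unchanged.

For a fixed $\mathcal A$, we have used at most $30(N+1)\le30\cdot2^k$ profiles. They are all accurate with probability at least $1/2$. Averaging over $\mathcal A$ proves the lemma. ∎

*Proof of Theorem 5.1.* Fix this realization. Let $C_2$ consist of all the types $d_{X,\rho}$. Let $C_1$ consist of $\mathrm{low}_1,\mathrm{mid}_1,\mathrm{high}_1$ and the types $c_{\mathcal A}$ that satisfy Lemma C.1, of which there are at least $2^{N-1}$.

Suppose that $c_{\mathcal A}\sim c_{\mathcal A'}$ for two distinct families, and without loss of generality let $X\in\mathcal A\setminus\mathcal A'$. We apply Lemma 3.1 in four steps. Each inversion follows from Lemma C.1, as in Appendix B.

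1. Given $X$, the types $c_{\mathcal A}$ and $c_{\mathcal A'}$ act as high and low. So $(c_{\mathcal A},c_{\mathcal A'})$ inverts $(d_{X,\mathrm{mid}},d_{X,\mathrm{low}})$ and $(d_{X,\mathrm{high}},d_{X,\mathrm{mid}})$, whose differences vanish on $J$. Hence $d_{X,\mathrm{high}}\sim d_{X,\mathrm{low}}$.
2. This last pair inverts $(\mathrm{mid}_1,\mathrm{low}_1)$ and $(\mathrm{high}_1,\mathrm{mid}_1)$. Hence $\mathrm{high}_1\sim\mathrm{mid}_1\sim\mathrm{low}_1$.
3. Against $\mathrm{high}_1$ and $\mathrm{low}_1$, seller 2 gets no task of $J$. So this pair inverts $(d_{Y,\mathrm{mid}},d_{Y',\mathrm{low}})$ and $(d_{Y,\mathrm{high}},d_{Y',\mathrm{mid}})$ for all $Y,Y'\in\mathcal P\cup\{J\}$. Hence all of $C_2$ sends one message.
4. The type $\mathrm{mid}_1$ gets $J\cup\{a,b\}$ against $d_{J,\mathrm{high}}$. Every $c_{\mathcal A''}\in C_1$ gets $J\cup\{a\}$ against $d_{J,\mathrm{low}}$. Given $J\cup\{a\}$, their marginal costs for $b$ are $L^2$ and $L$. So $(d_{J,\mathrm{high}},d_{J,\mathrm{low}})$ inverts $(\mathrm{mid}_1,c_{\mathcal A''})$, and all of $C_1$ sends one message.

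This contradicts the definition of $h^*$. So the types $c_{\mathcal A}\in C_1$ send distinct messages at $h^*$, and the communication is at least $N-1=2^{\Omega(m)}$. ∎

## D Proof of Theorem 6.1

Let $\mathcal E$ be a family of nonempty subsets of $M\setminus\{a,b\}$, each of size at most $k$. Let $\chi_{\mathcal E}(S)$ be 1 if $S$ contains a member of $\mathcal E$, and 0 otherwise. For $x\in\{a,b\}$, define the XOS type
$$f_{x,\mathcal E}(S)=\max\Big\{k\,\mathbf 1[x\in S],\ \max_{E\in\mathcal E}\big(|S\cap E|+(k+1-|E|)\,\mathbf 1[x\in S]\big)\Big\}.$$
Then $f_{x,\mathcal E}(S)\le k+\chi_{\mathcal E}(S)$, with equality when $x\in S$.

**Lemma D.1.** *Fix the rival's type, and suppose that $\chi_{\mathcal E}\le g$. Then the bundle $S$ of type $d+\gamma f_{x,\mathcal E}$ satisfies*
$$\Pr[\chi_{\mathcal E}(S)=1]\le\frac{\Delta(d,\gamma g)}{\gamma}+(k+1)\Pr[x\notin S].$$

*Proof.* We have $\gamma f_{x,\mathcal E}\le\gamma k+\gamma g$. So Lemma 3.2(1) gives $\mathbb E[f_{x,\mathcal E}(S)]\le k+\Delta(d,\gamma g)/\gamma$. Now take expectations in $f_{x,\mathcal E}(S)\ge k+\chi_{\mathcal E}(S)-(k+1)\mathbf 1[x\notin S]$. ∎

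For the rest of this appendix, let $M=J\cup\{a,b\}$ with $|J|=k$, and set
$$\delta=100k,\qquad\theta=100k\alpha\delta,\qquad\Gamma=100k\theta,\qquad H=\alpha(\Gamma k)^2.$$
Let $d_1(S)=H\,\mathbf 1[b\in S]$ and $d_2(T)=H\,\mathbf 1[a\in T]$. For families $\mathcal E_1,\mathcal E_2$ of nonempty subsets of $J$, put
$$c_1=d_1+\Gamma f_{a,\mathcal E_1},\qquad c_2=d_2+\Gamma f_{b,\mathcal E_2}.$$
All types below are XOS and bounded by $2H=2\cdot10^{12}\alpha^3k^8\le V$.

**Lemma D.2.** *Suppose that $\chi_{\mathcal E_1}(X)=\chi_{\mathcal E_2}(J\setminus X)=0$ for some $X\subseteq J$. Then at $(c_1,c_2)$ we have $\chi_{\mathcal E_1}(S)=\chi_{\mathcal E_2}(T)=0$ with probability at least $0.9$.*

*Proof.* Let $g(Y)=|Y\cap(J\setminus X)|$ and $g'(Y)=|Y\cap X|$. Then $\chi_{\mathcal E_1}\le g$ and $\chi_{\mathcal E_2}\le g'$. Every bound on $\mathrm{OPT}$ below uses the allocation $(X\cup\{a\},(J\setminus X)\cup\{b\})$.

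*Step 1.* Fix seller 1's type to be $t=d_1+\theta g$, and let $U$ be seller 2's utility. We show that $\mathbb E[g(S)]\le0.03$ at $(t,c_2)$.

At $(t,d_2+g')$ we have $\mathrm{OPT}=0$, so $\mathbb E_{d_2+g'}[g']=0$. Lemma 3.2(2) gives $\Delta(d_2,\Gamma g')\le k$. Lemma 3.2(1) then gives
$$U(c_2)\ge U(d_2)-\Gamma k-k.$$

At $(t,c_2)$ we have $\mathrm{OPT}\le\Gamma k$, so $\Pr[b\notin T]\le\alpha\Gamma k/H=1/(\Gamma k)$. Hence $\mathbb E_{c_2}[c_2-d_2]\ge\Gamma k-1$. Applying (1) twice, we obtain
$$
\begin{aligned}
U(d_2)-\delta\,\mathbb E_{d_2+\delta g}[g(T)]&\ge U(d_2+\delta g)\\
&\ge U(c_2)+\mathbb E_{c_2}[c_2-d_2]-\delta\,\mathbb E_{c_2}[g(T)]\\
&\ge U(d_2)-k-1-\delta\,\mathbb E_{c_2}[g(T)].
\end{aligned}
$$
Under exact assignment, $g(S)+g(T)$ is constant. So $\mathbb E[g(S)]$ at $(t,c_2)$ exceeds its value at $(t,d_2+\delta g)$ by at most $(k+1)/\delta\le0.02$. At the latter profile $\mathrm{OPT}\le\delta k$, so $\mathbb E[g(S)]\le\alpha\delta k/\theta=0.01$ there. This completes the step.

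*Step 2.* Now fix seller 2's type to be $c_2$. By Lemma 3.2(2) and Step 1, seller 1's loss satisfies
$$\Delta(d_1,\Gamma g)/\Gamma\le\theta k/\Gamma+0.03=0.04.$$
At $(c_1,c_2)$ we have $\mathrm{OPT}\le2\Gamma k$, so $(k+1)\Pr[a\notin S]\le2(k+1)/(\Gamma k)\le0.01$. Lemma D.1 gives $\Pr[\chi_{\mathcal E_1}(S)=1]\le0.05$.

Exchanging the sellers, $a$ with $b$, and $X$ with $J\setminus X$ gives $\Pr[\chi_{\mathcal E_2}(T)=1]\le0.05$. ∎

*Proof of Theorem 6.1.* We use the following theorem (Kalyanasundaram and Schnitger, 1992; Razborov, 1992): a public-coin protocol that decides, with probability at least $2/3$ on every input, whether two subsets of an $N$-element set intersect must exchange $\Omega(N)$ bits in the worst case. Our encoding follows Nisan and Segal (2006).

Let $k$ be even, let $\mathcal P$ be the family of $k/2$-element subsets of $J$, and let $N=|\mathcal P|$. Alice holds $\mathcal A\subseteq\mathcal P$ and Bob holds $\mathcal B\subseteq\mathcal P$. At a cost of two bits, we may assume that both are nonempty. Define
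$$\mathcal E_1=\{E\subseteq J:E\not\subseteq X\text{ for all }X\in\mathcal A\},\qquad \mathcal E_2=\{E\subseteq J:E\cap X\ne\emptyset\text{ for all }X\in\mathcal B\}. \tag{3}$$
Any $X\in\mathcal A\cap\mathcal B$ satisfies the hypothesis of Lemma D.2.

Conversely, suppose that $S\cup T\supseteq J$ and $\chi_{\mathcal E_1}(S)=\chi_{\mathcal E_2}(T)=0$. Then $X''\subseteq S\cap J\subseteq X'$ for some $X'\in\mathcal A$ and $X''\in\mathcal B$. These two sets have the same size, so $S\cap J\in\mathcal A\cap\mathcal B$.

Let $\Lambda$ be the expected communication. Alice and Bob run the mechanism on $(c_1,c_2)$, abort if it exceeds $10\Lambda$ bits, and report an intersection only if $S\cap J$ lies in both families. They never err on disjoint inputs, and otherwise err with probability at most $0.2$. So $\Lambda=\Omega(N)=2^{\Omega(m)}$, proving Part 1.

For Part 2, take an instance of Set Splitting, which is NP-complete (Garey and Johnson, 1979). It gives a family $\mathcal E$ of nonempty subsets of $J$, and asks for a partition of $J$ into two parts, neither of which contains a member of $\mathcal E$. Set $\mathcal E_1=\mathcal E_2=\mathcal E$ and $\alpha=2^{\lceil m^q\rceil}$. The types $c_1,c_2$ have $|\mathcal E|+1$ clauses each, with entries of polynomial length. If a splitting exists, then by Lemma D.2 the mechanism outputs one with probability at least $0.9$. A splitting can be verified in polynomial time, so $\mathrm{NP}=\mathrm{RP}$. ∎

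## E Proof of Theorem 7.1

Let $\alpha=\lceil m^{1/2-\varepsilon}\rceil$. For even $k$, set
$$\theta=10^4\alpha k,\qquad\Gamma=100\theta,\qquad r=100\alpha\Gamma(k+1)+1,\qquad H=200\alpha\Gamma k(k+1).$$
Choose the largest even $k$ with $rk+2\le m$. Since $rk=\Theta(\alpha^2k^3)$, we have $k=\Theta(m^{2\varepsilon/3})$. All types below are XOS and bounded by $O(m)$.

The tasks are $a$, $b$, and $r$ disjoint copies $J^1,\dots,J^r$ of a $k$-element set $J$. We write $X^s$ for the copy of $X\subseteq J$ in $J^s$. Let $\mathcal A,\mathcal B,\mathcal E_1,\mathcal E_2$ be as in (3), and let $d_1,d_2$ be as in Appendix D, with the present $H$. Lemma D.1 does not use exact assignment, so it applies here.

**Alice's type.** Let $\mathcal F_1$ consist of the copies of the members of $\mathcal E_1$ in all $r$ blocks, and let $c_1=d_1+\Gamma f_{a,\mathcal F_1}$.

**Choosing a block.** Consider seller 2's losses against $c_1$. Let $u_{s,X}(T)=\mathbf 1[T\cap X^s\ne\emptyset]$. For a sequence $X_1,\dots,X_t\in\mathcal A$, put
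$$d^t=d_2+100\sum_{s\le t}u_{s,X_s}.$$
Take any sequence of length $r$, and let $u=\sum_su_{s,X_s}$. At $(c_1,d_2+u)$, giving seller 2 only the task $b$ shows that $\mathrm{OPT}\le\Gamma(k+1)$. By Lemma 3.2(2),
$$U(d^0)-U(d^r)\le r+100\alpha\Gamma(k+1)<2r. \tag{4}$$

Alice builds a sequence greedily. At step $t$, she appends some $X_t\in\mathcal A$ with $\Delta(d^{t-1},100u_{t,X_t})\ge2$, if there is one. These losses telescope, so by (4) she gets stuck at some step $t\le r$. At that step,
$$\Delta(d^{t-1},100u_{t,X})<2\qquad\text{for all }X\in\mathcal A. \tag{5}$$
The construction depends only on $\mathcal A$ and the mechanism, so it requires no communication. Alice sends $t$ and $X_1,\dots,X_{t-1}$ to Bob, using $O(m)$ bits.

**Bob's type.** Let $\mathcal F_2$ be the copy of $\mathcal E_2$ in $J^t$, and let $c_2=d^{t-1}+100f_{b,\mathcal F_2}$.

**The outcome.** Suppose that $X\in\mathcal A\cap\mathcal B$. Put $X_s=X$ for $s\ge t$, and let $W=\bigcup_s(X_s)^s$. Consider the allocation that gives $W\cup\{a\}$ to seller 1 and the rest to seller 2. It costs $\Gamma k$ for $c_1$ and $100k$ for $c_2$. So $\mathrm{OPT}\le2\Gamma k$ at $(c_1,c_2)$. Each of the events $a\notin S$ and $b\notin T$ entails a cost of at least $H$, and therefore has probability at most $0.01/(k+1)$.

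Since $X\in\mathcal B$, we have $\chi_{\mathcal F_2}\le u_{t,X}$. Since $X\in\mathcal A$, (5) applies. Lemma D.1 gives $\Pr[\chi_{\mathcal F_2}(T)=1]\le0.03$.

For seller 1, let $g(S)$ be 1 if $S$ meets $\bigcup_sJ^s\setminus W$, and 0 otherwise. Then $\chi_{\mathcal F_1}\le g$. The allocation above shows that $\mathrm{OPT}\le100k$ at $(d_1+\theta g,c_2)$. By Lemma 3.2(2), seller 1's loss against $c_2$ satisfies
$$\Delta(d_1,\Gamma g)/\Gamma\le\theta/\Gamma+100\alpha k/\theta=0.02.$$
Lemma D.1 gives $\Pr[\chi_{\mathcal F_1}(S)=1]\le0.03$.

With probability at least $0.94$, both indicators vanish. Since $S\cup T\supseteq J^t$, the argument following (3) then shows that $S\cap J^t$ is the copy of a member of $\mathcal A\cap\mathcal B$. As in Appendix D, Alice and Bob can thus decide disjointness with $10\Lambda+O(m)$ bits. Hence $\Lambda\ge\Omega\big(\binom{k}{k/2}\big)-O(m)=2^{\Omega(m^{2\varepsilon/3})}$. ∎

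## F Proof of Theorem 7.2

*Proof of Part 1.* Seller $i$'s prices $p_j$ depend only on her rival's first message. She is prescribed to announce her true costs, and then to take a most profitable bundle containing $A_i=\{j:c_i(\{j\})\le p_j\}$. By subadditivity, adding a task of $A_i$ to a bundle never lowers her profit. So her bundle is most profitable among all bundles, and her behavior is dominant.

Every task lies in $A_1$ or $A_2$, so the allocation is feasible. Seller $i$'s bundle $S_i$ is at least as profitable as $A_i$. Therefore
$$c_i(S_i)\le c_i(A_i)+\sum_{j\in S_i\setminus A_i}p_j\le\sum_{j\in M}\min\{c_1(\{j\}),c_2(\{j\})\}\le m\cdot\mathrm{OPT}.$$
Each seller sends $m$ numbers and one bundle. ∎

We turn to Part 2. Set
$$R=20000\alpha,\qquad H=300R\alpha,\qquad r=4R,\qquad k=\lfloor m/(4r)\rfloor,\qquad N=\lfloor(4/3)^k/100\rfloor.$$
We may assume that $m=4rk$. For $C$ large enough, $N\ge1$ and all types below are bounded by $m^2$.

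**The random profile.** For $Z\subseteq M$ and a list $\mathcal D$ of $N$ subsets of $M\setminus Z$, each of size $k$, define
$$c_{Z,\mathcal D}(S)=H\,\mathbf 1[S\cap Z\ne\emptyset]+100\cdot\mathbf 1[S\ne\emptyset]+100\cdot\mathbf 1[S\text{ meets every entry of }\mathcal D].$$
This type is subadditive, since the last two terms sum to 100 or 200 on nonempty bundles.

Draw $n_1,n_2$ independently and uniformly from $\{r,\dots,2r-1\}$. Draw uniformly random pairwise disjoint sets $Z_1,Z_2,D$ of sizes $n_1k,n_2k,k$. For each $i$, form $\mathcal D_i$ by placing $D$ at a uniformly random position, and filling the other positions with independent uniform $k$-element subsets of $M\setminus Z_i$. Let $c_i=c_{Z_i,\mathcal D_i}$.

We have $\mathrm{OPT}\le400$. So, except with probability $0.01$, each seller $i$ avoids $Z_i$ and hence performs all of $Z_{3-i}$. Each of the $N-1$ other entries of $\mathcal D_i$ misses $Z_{3-i}$ with probability at most $(3/4)^k$. So, except with probability $0.03$ in total, each seller $i$ avoids $Z_i$ and meets all these entries of her list. Some seller also meets $D$. The distribution is symmetric, so we may assume that the event
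$$F:\qquad T\cap Z_2=\emptyset\ \text{ and }\ T\text{ meets every entry of }\mathcal D_2$$
has probability at least $0.48$, over the profile and the realization.

Let $W=M\setminus Z_1$. Say that $c_1$ **passes** in a realization if both of the following hold against $c_1$:

- Seller 2's type $R\,\mathbf 1[T\cap W\ne\emptyset]$ gets no task of $W$.
- Seller 2's type $3R\,\mathbf 1[T\ne\emptyset]$ gets a nonempty bundle.

The optima of these two profiles are at most $200$ and $3R$. So the conditions fail with probabilities at most $200\alpha/R=0.01$ and $3R\alpha/H=0.01$. Fix a realization and a value of $Z_1$ such that, conditional on them, the probability that $F$ holds and $c_1$ passes is at least $0.4$.

Under this conditioning, $\mathcal D_1$ is a list of independent uniform $k$-element subsets of $W$, and $D$ is its entry at a uniformly random position. Given these, $Z_2$ is a uniform subset of $W\setminus D$ of size $n_2k$, with $n_2$ uniform. We identify a list $\mathcal D$ with the type $c_{Z_1,\mathcal D}$.

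**Menus.** Let $\mathcal D$ pass. Its **menu** is the finite set of pairs $(T,p)$ of a bundle and a payment that seller 2's types obtain against it. By truthfulness, each type obtains a best pair in the menu. Let $P$ be the largest payment in the menu. For $Z\subseteq W$, let
$$\sigma_{\mathcal D}(Z)=P-\max\{p:(T,p)\text{ is in the menu and }T\cap Z=\emptyset\}.$$
The function $\sigma_{\mathcal D}$ is monotone, and $\sigma_{\mathcal D}(\emptyset)=0$. By the first passing condition, it is well defined and at most $R$. By the second, the empty bundle is paid at most $P-3R$, if it is in the menu.

For a $k$-element set $D'\subseteq W$, let
$$\mu_{\mathcal D}(D')=\mathbb E\big[\sigma_{\mathcal D}(Z\cup D')-\sigma_{\mathcal D}(Z)\big],$$
where $Z$ is a uniform subset of $W\setminus D'$ of size $nk$, and $n$ is uniform in $\{r,\dots,2r-1\}$. Call a list **good** if it passes and at least $N/10$ of its entries $D'$ have $\mu_{\mathcal D}(D')\ge10$.

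**Lemma F.1.** *For every passing list, the average of $\mu_{\mathcal D}$ over all $k$-element subsets of $W$ is at most $1/4$. A random list is good with probability at least $0.2$.*

*Proof.* Order $W$ at random and cut it into blocks of size $k$. There are more than $2r$ blocks. For a uniform $D'$, the pair $(Z,D')$ is distributed as the union of the first $n$ blocks together with block $n+1$. The increments for $n=r,\dots,2r-1$ telescope to at most $R$. So the average is at most $R/r=1/4$.

Now suppose that $F$ holds and that $\mathcal D=\mathcal D_1$ passes. Seller 2's cost is 200, so her utility is at most $P-\sigma_{\mathcal D}(Z_2)-200$. A bundle that avoids $Z_2\cup D$ costs her at most 100, so she could obtain at least $P-\sigma_{\mathcal D}(Z_2\cup D)-100$. Hence
$$\sigma_{\mathcal D}(Z_2\cup D)-\sigma_{\mathcal D}(Z_2)\ge100.$$
By Markov's inequality, $F$ has probability at most $\mu_{\mathcal D}(D)/100$ given a passing list and the position of $D$. Given a list that passes but is not good, $F$ therefore has probability at most $0.1+0.1$. So $0.4\le\Pr[\text{good}]+0.2$. ∎

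For a passing list, define a type of seller 2 by $e_{\mathcal D}(\emptyset)=0$ and
$$e_{\mathcal D}(T)=2R-\lfloor\sigma_{\mathcal D}(W\setminus T)\rfloor\qquad\text{for }T\ne\emptyset.$$
It is monotone and lies in $[R,2R]$ on nonempty bundles, so it is subadditive. Let $\ell(\mathcal D)$ be the leaf reached by the profile $(\mathcal D,e_{\mathcal D})$.

**Lemma F.2.** *If $\ell(\mathcal D)=\ell(\mathcal D')$, then $|\mu_{\mathcal D}-\mu_{\mathcal D'}|\le4$ everywhere.*

*Proof.* Write $\sigma,P,e$ and $\sigma',P',e'$ for the objects associated with the two lists. Let $T$ be seller 2's bundle at the common leaf. Against $\mathcal D$, type $e$ can secure $P-2R$, so $T\ne\emptyset$. Put $Z_0=W\setminus T$.

The profiles that reach a leaf form a product set. So $(\mathcal D',e)$ reaches the same leaf, where $e$ has utility at most $P'-\sigma'(Z_0)-2R+\sigma(Z_0)$. For any $Z\subseteq W$, the best-paid bundle that avoids $Z$ would give $e$ utility at least $P'-\sigma'(Z)-2R+\sigma(Z)-1$. With $\psi=\sigma-\sigma'$, truthfulness yields $\psi(Z)\le\psi(Z_0)+1$.

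The profile $(\mathcal D,e')$ similarly yields $\psi(Z)\ge\psi(Z_0)-1$. Since $\psi(\emptyset)=0$, we have $|\psi|\le2$ everywhere, and the lemma follows. ∎

*Proof of Part 2.* Partition the good lists according to $\ell$. Fix a class and a list $\mathcal D$ in it, and let $\mathcal H=\{D':\mu_{\mathcal D}(D')\ge5\}$. By Lemma F.1, $\mathcal H$ contains at most a $1/20$ fraction of the $k$-element subsets of $W$. By Lemma F.2, every list in the class has at least $N/10$ entries in $\mathcal H$. By Hoeffding's inequality, the class has probability at most $e^{-N/200}$.

The good lists have total probability at least $0.2$, so the realization reaches at least $0.2\,e^{N/200}$ leaves. Its communication is therefore $\Omega(N)=2^{\Omega(m/\alpha)}$. ∎
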